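\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\vC}{\mathcal{C}}
\newcommand{\vE}{\mathcal{E}}
\newcommand{\vF}{\mathcal{F}}
\newcommand{\vK}{\mathcal{K}}
\newcommand{\vZ}{\mathcal{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\PMap}{\operatorname{PMap}}
\newcommand{\sm}{\setminus}
\newcommand{\om}{\omega}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{main}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}
\title[Geometric purely pseudo-Anosov normal subgroups]{Purely pseudo-Anosov normal subgroups can be geometric}
\author{Claude}
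\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the extended mapping class group of every closed surface of genus at least three has a purely pseudo-Anosov normal subgroup whose automorphism group and abstract commensurator are the whole extended mapping class group. This disproves the conjecture, formulated by McLeay after Brendle--Margalit, that geometric normal subgroups are characterised by the supports of their elements. The rigidity comes from intersecting surface subgroups. To construct the examples we show that any finite family of virtually special convex cocompact subgroups is virtually contained in a purely pseudo-Anosov normal subgroup.
\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}
Let $\Sigma$ be a closed orientable surface of genus at least three. Write $\Map^\pm(\Sigma)$ for its extended mapping class group, $\Map(\Sigma)$ for the orientation-preserving subgroup, and $\vC(\Sigma)$ for its curve graph. A normal subgroup $N$ is \emph{geometric} if conjugation identifies $\Map^\pm(\Sigma)$ with $\Aut N$. A subgroup of $\Map(\Sigma)$ is \emph{purely pseudo-Anosov} if all of its non-trivial elements are pseudo-Anosov.

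\begin{main}\label{thm_main}
There is a purely pseudo-Anosov normal subgroup $N$ of $\Map^\pm(\Sigma)$ for which the natural homomorphisms
\[
\Map^\pm(\Sigma) \to \Aut N \to \Comm N
\]
are isomorphisms. Given $R>0$, we may choose $N$ so that each non-trivial element moves each vertex of $\vC(\Sigma)$ a distance greater than $R$.
\end{main}

Here $\Comm N$ is the abstract commensurator. The restriction on the genus is necessary, since in lower genus the centre is non-trivial and acts trivially on every subgroup. Letting $R$ grow gives infinitely many examples in each genus.

\subsection*{Supports}
Brendle--Margalit proved that a normal subgroup is geometric once it has an element of small support \cite{BM}. McLeay extended this to punctured surfaces \cite{Mc1}, and then showed that on the Cantor tree, where every finite-type subsurface is small, no hypothesis is needed \cite{Mc2}. In the other direction, suitable powers of elements of large support normally generate free groups or other right-angled Artin groups, and these are not geometric \cite{DGO,CMM}. This evidence led to the following proposed classification, which generalises a conjecture of Brendle--Margalit.

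\begin{conj}[{\cite[Conjecture 1.3(2)]{Mc2}}]\label{conj}
A normal subgroup is geometric if and only if it has two elements with disjoint supports that are separated by a pair of pants.
\end{conj}

Theorem \ref{thm_main} shows that the `only if' direction fails on every closed surface of genus at least three. In fact no condition on supports can characterise the geometric normal subgroups. By Dahmani--Guirardel--Osin \cite{DGO}, our group $N$ contains a normal subgroup of $\Map^\pm(\Sigma)$ which is free of infinite rank, and so is not geometric. In both groups the support of every non-trivial element is all of $\Sigma$.

\subsection*{Surface subgroups}
We say that $N$ \emph{virtually contains} $K$ if $N\cap K$ has finite index in $K$. A finitely generated subgroup of a mapping class group is \emph{convex cocompact} if its orbit map to the curve graph is a quasi-isometric embedding; equivalently, its orbits in Teichm\"uller space are quasiconvex \cite{FMo,Ha,KL1}. A \emph{test family} is a finite family of convex cocompact subgroups, each of which is infinite cyclic or a closed surface group. Our substitute for an element of small support is the following.

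\begin{main}\label{thm_test}
There is a test family $\vK$ in $\Map(\Sigma)$ with the following property. If $N$ is a purely pseudo-Anosov normal subgroup of $\Map^\pm(\Sigma)$ which virtually contains every member of $\vK$, then every isomorphism between finite-index subgroups of $N$ is conjugation by a unique element of $\Map^\pm(\Sigma)$.
\end{main}

\subsection*{Normal closures}
It remains to find such a group $N$. For cyclic subgroups this is done in \cite{DGO}, and that method applies to almost malnormal families. Our test families are far from malnormal, because their intersections are the source of the rigidity. We prove the following, in which `special' means compact special in the sense of Haglund--Wise. Cyclic groups and surface groups are virtually special.

\begin{main}\label{thm_fill}
Let $\vK$ be a finite family of virtually special convex cocompact subgroups of $\Map(\Sigma)$, and let $R>0$. There is a purely pseudo-Anosov normal subgroup of $\Map^\pm(\Sigma)$ which virtually contains every member of $\vK$, and whose non-trivial elements move each vertex of $\vC(\Sigma)$ a distance greater than $R$.
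\end{main}

\subsection{Earlier examples}
The first purely pseudo-Anosov normal subgroups were found by Whittlesey, for punctured spheres and in genus two \cite{Wh}. The general case is in \cite{DGO}. All of these groups are free.

Purely pseudo-Anosov surface subgroups were first constructed by Kent--Leininger, who developed an idea of Wright to obtain a type-preserving representation of the figure-eight knot group \cite{KL2}. We use a version of their construction on the six-punctured sphere. They expected their surface groups to be convex cocompact. We need this for our version, and we prove it with the Deligne--Mostow representation \cite{DM}. The suggestion of looking for surface groups in ball quotients is due to Agol, see \cite[Section 1.1]{KL2}.

The proof of Theorem \ref{thm_fill} adapts the height reduction argument of Agol--Groves--Manning for hyperbolic groups \cite[Appendix]{Ag} to a space which is not locally finite. For related results on heights and fillings in acylindrically hyperbolic groups, see \cite{AM} and \cite{Wan}.

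\subsection{Ivanov's metaconjecture}
Following Ivanov \cite{Iv2}, the usual proof that a normal subgroup is geometric recovers a complex of subsurfaces from the commuting pairs of elements. A purely pseudo-Anosov group has cyclic centralisers, so there is nothing to recover in this way. Theorem \ref{thm_main} shows that such a group can nevertheless be `sufficiently rich' in the sense of Ivanov's metaconjecture. We turn each automorphism of $N$ into a quasi-isometry of $\Map^\pm(\Sigma)$. The reduction to the curve graph is then supplied by the theorem of Behrstock--Kleiner--Minsky--Mosher \cite{BKMM}.

\subsection{Outline of the paper}
Section \ref{sec_surfaces} constructs the surface groups, and Section \ref{sec_fill} proves Theorem \ref{thm_fill}. In Section \ref{sec_rigid} we introduce rigid subgroups and find a test family for the six-punctured sphere. Section \ref{sec_closed} passes to closed surfaces. Theorems \ref{thm_test} and \ref{thm_main} are proved in Section \ref{sec_aut}.

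\subsection*{Conventions}
We write $S_{g,n}$ for the surface of genus $g$ with $n$ marked points, $\PMap$ for the subgroup of $\Map$ fixing each marked point, and $c_g$ for the conjugation $h\mapsto ghg^{-1}$. Two pseudo-Anosov classes are \emph{independent} if they have no common non-trivial power. We use the following facts without mention, see \cite{Iv1}. The normaliser of a pseudo-Anosov cyclic group is virtually cyclic. Two independent classes have finite common centraliser. All sufficiently high powers of finitely many pairwise independent classes freely generate a free group. A purely pseudo-Anosov group is cyclic or contains two independent elements.

\section{The surface groups}\label{sec_surfaces}
Let $\phi=(1+\sqrt5)/2$, and identify $a+b\phi\in\ZZ[\phi]$ with $(a,b)\in\ZZ^2$. Multiplication by $\phi$ extends to the orientation-reversing map $(a,b)\mapsto(b,a+b)$ of $\RR^2$. Put $\psi=\phi^3$, so that
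\begin{equation}\label{eq_units}
\psi-1=2\phi \quad\text{and}\quad \psi+1=2\phi^2 .
\end{equation}
The \emph{pillowcase} $Q$ is the quotient of $\RR^2$ by the maps $z\mapsto\pm z+2w$, with $w\in\ZZ^2$. It is a sphere, its four \emph{corners} are the image of $\ZZ^2$, and we write $Q^\circ$ for their complement. By \eqref{eq_units}, the fixed points of $\psi$ on $Q$ are exactly the corners. Moreover, $\psi$ commutes on $Q$ with every map $z\mapsto\pm\phi^kz+w$, where $w\in\ZZ^2$.

Let $U$ be the universal cover of $\RR^2\sm\ZZ^2$, and hence of $Q^\circ$. Let $\Gamma^+$ be the group of all lifts to $U$ of the maps $z\mapsto\pm\phi^kz+w$. The lifts of the maps $z\mapsto\pm\psi^{2k}z+2w$ form a torsion-free subgroup $\Gamma$ of finite index, namely the fundamental group of the mapping torus of $\psi^2$ on $Q^\circ$.

For each $x\in U$, mark $Q$ at the four corners and at the images of $x$ and of $y=\psi x$. This gives a bundle of six-times marked spheres over the contractible space $U$, on which $\Gamma^+$ acts. We obtain a homomorphism
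\[
\Delta:\Gamma^+\to\Map^\pm(S_{0,6}).
\]
To compute $\Delta(\gamma)$ at a base point $x$, apply the affine map and then slide the two marked points along a path in $U$ from $\gamma x$ to $x$.

\subsection*{The hyperbolic structure}
Consider the lifts to $U$ of the parallelograms with vertices $w$, $w+\phi^k$, $w+\phi^{k+1}$, $w+\phi^{k+2}$. Regarded as flattened ideal tetrahedra, they form the universal cover of the standard triangulation of the figure-eight knot complement, which is the punctured torus bundle with monodromy $\phi^2$, see \cite{Gu}. This is the tessellation of $\HH^3$ by regular ideal tetrahedra. Thus $\Gamma^+$ is a lattice in $\operatorname{Isom}\HH^3$, and its parabolic points are the cusps of $U$.

\begin{prop}\label{prop_cc}
The homomorphism $\Delta$ is injective on $\Gamma$. It takes parabolic elements of $\Gamma$ to reducible classes, loxodromic elements to pseudo-Anosov classes, and cocompact Fuchsian subgroups to convex cocompact subgroups.
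\end{prop}

We first bound the distortion. Fix $o\in\HH^3$ and a word length on $\Map^\pm(S_{0,6})$.

\begin{lem}\label{lem_dist}
There is a constant $\kappa$ with $d(o,\gamma o)\le \kappa|\Delta(\gamma)|+\kappa$ for all $\gamma\in\Gamma^+$.
\end{lem}

\begin{proof}
We will find the action of $\Gamma^+$ on Minkowski space $\RR^{3,1}$ inside a homological representation of the mapping class group.

Lift to $U$ the union of the three parallelograms
\[
\{0,1,\phi,\phi^2\},\qquad\{0,\phi,\phi^2,\phi^3\},\qquad\{-\phi,0,1,\phi^2\}.
\]
Let $f$ be the lift of $\phi$ taking the first to the second, and let $\tau$ be the lift of $z\mapsto1-z$ preserving the third. These generate $\Gamma^+$. Indeed, the elements $f^k\tau f^{-k}$ for $k=0,1,2$ are the half-turns in the sides of the triangle $\{0,1,\phi\}$, so they generate all lifts of the maps $z\mapsto\pm z+w$.

Represent each ideal vertex $p$ by a future-pointing null vector $v_p\in\RR^{3,1}$, scaled so that adjacent vertices have product $-1$. If two tetrahedra share the face $\{a,b,c\}$ and have opposite vertices $d,d'$, then $v_d+v_{d'}=v_a+v_b+v_c$. Hence
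\begin{equation}\label{eq_action}
\begin{aligned}
f&: v_0\mapsto v_0, \qquad v_1\mapsto v_\phi\mapsto v_{\phi^2}\mapsto v_0-v_1+v_\phi+v_{\phi^2},\\
\tau&: v_0\leftrightarrow v_1,\qquad v_{\phi^2}\mapsto v_0+v_1-v_\phi+v_{\phi^2},\qquad v_\phi\mapsto2v_0+2v_1-v_\phi,
\end{aligned}
\end{equation}
where the last formula follows from the previous one and $\tau^2=1$.

Take the base point $x=(\frac12,0)$, so that $y=(\frac12,1)$. Name the corners $A=(0,0)$, $B=(1,0)$, $C=(1,1)$ and $D=(0,1)$. The unit square is the \emph{front} of $Q$ and its complement is the \emph{back}. The \emph{seam} between them passes through $A,x,B,C,y,D$ in this order.

Let $V$ be the real first homology of the cyclic triple cover of $Q$ which has the same non-trivial monodromy $\om$ about all six points. The cover has genus four, and the deck transformation $\om$ makes $V$ a complex vector space of dimension four, with $1+\om+\om^2=0$. Each mapping class acts on $V$, up to a power of $\om$, and the orientation-reversing classes act antilinearly. We may identify $V$ with the homology relative to the ramification points, modulo the deck-invariant classes. So lifts of arcs between marked points define vectors in $V$.

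Fix a lift of the front, and let $e_1,\dots,e_6$ be its sides, lying over $Ax$, $xB$, $BC$, $Cy$, $yD$, $DA$. One lift of the back has sides $\om^ie_i$. The relations $\sum e_i=\sum\om^ie_i=0$ give
\[
e_5=\om e_1-e_2+\om e_4 \quad\text{and}\quad e_6=\om^2e_1-e_3+\om^2e_4,
\]
and $e_1,\dots,e_4$ is a basis. The rotation $\Delta(\tau)$ has a lift which takes the chosen front to this back. It acts by the linear map
\[
T:\quad e_1\mapsto-\om^2e_2,\quad e_2\mapsto-\om e_1,\quad e_3\mapsto-e_6,\quad e_4\mapsto-\om^2e_5 .
\]

The map $\phi$ takes the front to the parallelogram $(0,0),(0,1),(1,2),(1,1)$, and takes $x,y$ to $(0,\frac12),(1,\frac32)$. To obtain $\Delta(f)$ we slide these points straight back, the first through the front and the second through the back. The six sides of the image polygon then become the seam arc $Ax$, a front arc $xD$, a back arc $DB$, a back arc $By$, the seam arc $yC$, and an arc $CA$ which starts in the front and crosses $xB$. The polygon meets the front in one piece and passes to the back across $xB$ and $yD$. It lies behind its first side and in front of its fifth. If we lift its front piece to the chosen front, then both back pieces lie in the lift with sides $\om^{i+1}e_i$. So $\Delta(f)$ acts by the antilinear map
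\[
\Phi:\quad e_1\mapsto\om^2e_1,\quad e_2\mapsto-e_1-e_6,\quad e_3\mapsto\om e_6+\om^2e_1+e_2,\quad e_4\mapsto\om e_3+\om^2e_4 .
\]
In our basis,
\[
Tz=\begin{pmatrix}0&-\om&-\om^2&-1\\-\om^2&0&0&\om^2\\0&0&1&0\\0&0&-\om^2&-1\end{pmatrix}z,
\qquad
\Phi z=\begin{pmatrix}\om^2&\om&-\om&0\\0&0&1&0\\0&1&-\om&\om\\0&-\om^2&1&\om^2\end{pmatrix}\bar z .
\]
Now embed $\RR^{3,1}$ in $V$ by
\begin{align*}
v_0&\mapsto(-\om,1,1,1), & v_\phi&\mapsto(\om^2,1,2,1+2\om),\\
v_1&\mapsto(0,-\om,1,\om), & v_{\phi^2}&\mapsto(1-\om,2,3-\om,2+2\om).
\end{align*}
These four vectors are independent over $\RR$. Multiplying out, we find that $\Phi$ and $T$ act on them by exactly the formulas \eqref{eq_action}.

It follows that the operator norm of $\Delta(\gamma)$ on $V$ is at least a constant multiple of the norm of $\gamma$ on $\RR^{3,1}$, which is comparable to $e^{d(o,\gamma o)}$. The norm on $V$ is at most exponential in word length, and the lemma follows.
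\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_cc}]
By Lemma \ref{lem_dist} the kernel of $\Delta$ is finite, so it meets $\Gamma$ trivially. When $x$ is near a cusp, both $x$ and $y$ lie in a small disc about a corner. The stabiliser of the cusp preserves the boundary of this disc, so parabolic elements have reducible image.

For the converse we argue as in \cite{KL2}. Suppose that $\gamma\in\Gamma$ is non-trivial and that $\Delta(\gamma)$ is not pseudo-Anosov. After passing to a power, $\Delta(\gamma)$ fixes an essential curve $c$. We show that $\gamma$ fixes a cusp.

Suppose that $c$ has two corners on each side. Its image $\bar c$ in $Q^\circ$ is essential, and no non-zero power of $\psi$ fixes $\bar c$, so $\gamma\in\pi_1(Q^\circ)$. Forgetting $y$, we see that the point push along $\gamma$ fixes $c$, so $\gamma$ can be homotoped off $\bar c$ \cite{Kra}. Forgetting $x$ shows in the same way that $\gamma$ can be homotoped off $\psi^{-1}\bar c$. These two curves fill $Q^\circ$, so $\gamma$ is peripheral.

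Suppose next that $c$ bounds a disc with exactly one corner. If the disc contains $x$ then, after forgetting $y$, we have an invariant class of arcs from $x$ to the corner. Its lift to $U$ ends at a cusp fixed by $\gamma$. If the disc contains only $y$, we forget $x$ and apply $\psi^{-1}$.

Otherwise $c$ surrounds an arc from $x$ to $y$. Lift it to a path $a$ in $\RR^2$, from $x$ to $\pm\psi x+2w$. By \eqref{eq_units} we have $\pm\psi-1=2u$ for a unit $u$ of $\ZZ[\phi]$. Since $a(t)\notin x+2\ZZ^2$ for $t>0$, the path
\[
t\mapsto(2u)^{-1}(a(t)-x-2w)=x+(2u)^{-1}(a(t)-a(1))
\]
runs from a lattice point to $x$ and otherwise avoids $\ZZ^2$. It therefore determines a cusp of $U$. This cusp is unchanged by isotopies of the arc and by motions of $x$, and the construction is $\Gamma$-equivariant. So again $\gamma$ fixes a cusp.

Finally, the image of a cocompact Fuchsian subgroup is purely pseudo-Anosov, and it is undistorted by Lemma \ref{lem_dist}. Every finitely generated subgroup with these two properties is convex cocompact \cite{BBKL}.
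\end{proof}

From now on we regard $\Gamma$ as a subgroup of $\Map(S_{0,6})$.

\section{Constructing normal subgroups}\label{sec_fill}
We prove Theorem \ref{thm_fill} by passing through a finite sequence of quotients, so we need a setting which survives each step. Call $(G,X,\vK)$ a \emph{system} if the following hold.
\begin{enumerate}
\item $X$ is a hyperbolic Cayley graph of $G$, for a generating set which may be infinite.
\item For each $\epsilon$ there is $L$ such that, whenever $d(x,y)\ge L$, only finitely many elements of $G$ move both $x$ and $y$ by at most $\epsilon$.
\item $\vK$ is a finite list of finitely generated virtually special subgroups, each quasi-isometrically embedded in $X$.
\end{enumerate}
The members of $\vK$ are then hyperbolic groups. A \emph{coset} will mean a left coset of a member of the list, where cosets of different members count as different. A \emph{cluster} is a non-empty set of cosets whose stabilisers have infinite intersection. The \emph{height} of the system is the largest size of a cluster, or zero if there is none. The first lemma does not use specialness.

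\begin{lem}\label{lem_finite}
For distinct cosets $Z_1,\dots,Z_m$, let $D_r$ be the set of points of $Z_1$ within distance $r$ of every $Z_i$. For each $r$ there is $r'$ such that the tuples $(x;Z_1,\dots,Z_m)$ with $x\in D_r$ and $\operatorname{diam}D_r>r'$, for all $m$, fall into finitely many $G$-orbits.

Moreover, clusters are finite and fall into finitely many orbits, and the intersection of the stabilisers in a cluster is quasiconvex in each of them.
\end{lem}

\begin{proof}
Translate so that $x=1$. Choose $y\in D_r$ with $d(x,y)\ge r'/2$, and $x',y'\in Z_i$ within $r$ of $x,y$. Word geodesics from $x$ to $y$ in $Z_1$ and from $x'$ to $y'$ in $Z_i$ are at Hausdorff distance at most some $r_1\ge r$ depending only on $r$. Let $L$ be given by (2) for $\epsilon=2r_1$, and put $r'=2L$. Replace $y$ by the first vertex of its path at distance at least $L$ from $x$, and $y'$ by a vertex of $Z_i$ within $r_1$ of it. Now $y$ and $x'^{-1}y'$ have bounded length in members of $\vK$, so they take finitely many values. If $x'$ and $x''$ give the same values, then $x''x'^{-1}$ moves $x$ and $y$ by at most $2r_1$. There are thus finitely many possibilities for $x'$, and so for $Z_i$.

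Suppose that the common stabiliser $I$ of $Z_1,\dots,Z_m$ is infinite. It contains an element $g$ of infinite order. The cosets are uniformly quasiconvex, so the middle part of a geodesic $[g^{-k},g^k]$ is uniformly close to each $Z_i$. Hence $D_{r_0}$ is unbounded for a uniform $r_0$, which gives the finiteness statements. The convex hull of $D_{r_0}$ in $Z_1$ lies in some $D_r$, and $I$ has finitely many orbits in $D_r$. So $I$ is quasiconvex.
\end{proof}

\begin{prop}\label{prop_height}
Let $(G,X,\vK)$ be a system of height $n\ge1$, and let $R>0$. There is a normal subgroup $N$, meeting the $R$-ball of $X$ only in the identity, such that the image of the system in $G/N$ is a system of height less than $n$.
\end{prop}

\begin{proof}
Call a cluster $\vZ$ of size $n$ a \emph{top cluster}. Its setwise stabiliser $P_\vZ$ contains the intersection $I_\vZ$ of the stabilisers with finite index. So $P_\vZ$ is quasi-isometrically embedded and residually finite. By maximality of $n$, the stabiliser of a coset $Z\notin\vZ$ meets $P_\vZ$ in a finite group, and so does $P_{\vZ'}$ for a top cluster $\vZ'\ne\vZ$. Choose orbit representatives $\vZ_j$, with stabilisers $P_j$, and for $\vZ=g\vZ_j$ put $W_\vZ=gP_j$. Lemma \ref{lem_finite}, applied to the list $\vK\cup\{P_j\}$, gives the following.
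\begin{enumerate}
\item[(a)] The nearest point projection of $W_\vZ$ to another $W_{\vZ'}$, or to a coset $Z\notin\vZ$, has uniformly bounded diameter. If $Z\in\vZ$ then $W_\vZ$ lies in a uniform neighbourhood of $Z$.
\item[(b)] For each $r$ there is $r'$ such that the intersection of the $r$-neighbourhoods of $n$ distinct cosets has diameter at most $r'$, or lies within $r'$ of some $W_\vZ$.
\end{enumerate}

\emph{Step 1: the cusped space.} Add finite generating sets of the $P_j$ to that of $G$. Let $Y$ be obtained from $X$ by attaching a combinatorial horoball \cite{GM} to each $W_\vZ$. The \emph{depth} of a point is its distance from $X$. By (a), $X$ is hyperbolic relative to the sets $W_\vZ$, so $Y$ is hyperbolic \cite[Theorem 1.1]{Si}. The inclusion $X\to Y$ is uniformly proper.

For a coset $Z$, form a graph $\hat Z$ from the Cayley graph of $Z$ and the horoballs of the top clusters containing $Z$, by equivariantly joining each vertex of depth zero in these horoballs to a nearby vertex of $Z$. The natural map $\hat Z\to Y$ is a uniform quasi-isometric embedding. Indeed, by (a) it has a coarsely Lipschitz coarse left inverse, given by nearest point projection on $X$, the identity on the horoballs of $\hat Z$, and a constant on each other horoball. In the same way, each horoball is quasi-isometrically embedded. We claim the following.
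\begin{enumerate}
\item[(c)] For each $r$ there is $T$ such that no geodesic of length $2T$ in $Y$ with midpoint in $X$ lies within $r$ of each of $\hat Z_1,\dots,\hat Z_n$, for $n$ distinct cosets.
\end{enumerate}
A point of such a geodesic at depth greater than $r$ lies in a horoball belonging to all the $\hat Z_i$, which must be the horoball of $\{Z_1,\dots,Z_n\}$. Every other point is boundedly close to all the $Z_i$. By (b), if $T$ is large then the whole geodesic is boundedly close to one horoball. But the midpoint of a long geodesic in a horoball is deep, which proves (c).

\emph{Step 2: filling.} Choose finite-index normal subgroups $N_j$ of $P_j$, contained in $I_{\vZ_j}$. Let $N_\vZ\le I_\vZ$ be their conjugates and let $N$ be the normal subgroup they generate. Put $\bar G=G/N$, $\bar X=N\backslash X$ and $\bar Y=N\backslash Y$. Given $R_0$, we can arrange that
\begin{enumerate}
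\item[(d)] $N\cap P_j=N_j$, and each non-trivial element of $N$ moves each vertex of $X$ by more than $10R_0$ in $Y$.
\end{enumerate}
To see this, let $A$ be a large ball about $1$ in $X$. By \cite[Theorem 1.2]{Si}, the family $\{P_j\}$ is hyperbolically embedded in $(G,A)$. By \cite[Theorem 7.15(a),(c)]{DGO}, if the $N_j$ avoid a certain finite set of non-trivial elements then $P_j/N_j$ and $A$ inject into $\bar G$. This gives (d). In particular, $Y\to\bar Y$ is an isometry on $R_0$-balls centred in $X$, and the horoballs of $\bar Y$ are combinatorial horoballs over the finite groups $P_j/N_j$. We take $R_0\ge R$, and large compared with the constants below that are called \emph{uniform}. These depend neither on $R_0$ nor on the $N_j$.

For $K\in\vK$, let $N_K\le K$ be generated by the $N_\vZ$ with $K\in\vZ$. The groups $K\cap P_\vZ$, for these $\vZ$, represent a finite almost malnormal family of quasiconvex subgroups of $K$. Wise's malnormal special quotient theorem says that $K/N_K$ is virtually special whenever the $N_\vZ$ lie in certain prescribed finite-index subgroups \cite{Wi}, \cite[Theorem A.8]{Ag}. We impose this as well.

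\emph{Step 3: hyperbolicity.} The group $N$ is generated by elements which move some vertex of $Y$ by at most one. So $\pi_1(\bar Y)$ is normally generated by loops of uniformly bounded length. Each ball of radius $R_0/3$ in $\bar Y$ is isometric to a ball in $Y$ or in a combinatorial horoball. By the Cartan--Hadamard theorem for hyperbolic spaces \cite[Theorem A.1]{Co}, $\bar Y$ is $\delta$-hyperbolic for a uniform $\delta$. Its horoballs are attached along sets of bounded diameter, so $\bar X$ is quasi-isometrically embedded in $\bar Y$. This proves (1).

\emph{Step 4: acylindricity.} Let $x,y\in\bar X$ be far apart, and let $\ell$ be a geodesic between them in $\bar Y$. Let $J$ be the set of elements moving both by at most $\epsilon$. These carry the middle part $\ell'$ of $\ell$ into the $2\delta$-neighbourhood of $\ell$. If $\ell'$ has a vertex of depth greater than $2\delta+1$, then they carry its horoball to one of the finitely many horoballs entered by $\ell$. Horoball stabilisers in $\bar G$ are finite, so $J$ is finite.

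Otherwise, choose vertices $u,v\in\ell'$ at a distance $L_0$. Sort the elements $g\in J$ into finitely many classes according to the vertices of $\ell$ nearest to $gu$ and $gv$. If $g,g'$ are in one class then $g^{-1}g'$ moves $u$ and $v$ by at most $4\delta+2$. By (d) it lifts to an element of $G$ doing the same to fixed lifts of $u$ and $v$. These lifts have uniformly bounded depth, so for a large uniform $L_0$ there are finitely many such elements. This proves (2).

\emph{Step 5: the subgroups.} Consider the map $N_K\backslash\hat K\to\bar Y$, and a geodesic in the domain whose length is small compared with $R_0$. If it comes near depth zero then it lifts to $\hat K$, and its image is a uniform quasigeodesic by (d). If it does not, then it lies deep in a horoball, and this horoball maps isomorphically because $N_K\cap P_\vZ=N_\vZ=N\cap P_\vZ$. By the local-to-global principle for quasigeodesics, the map is a uniform quasi-isometric embedding.

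It follows that each element of $K\cap N$ agrees, modulo $N_K$, with one that moves the vertex $1$ a uniformly bounded distance. By (d) we have $K\cap N=N_K$. So the image $\bar K=K/N_K$ is virtually special. It is quasi-isometrically embedded in $N_K\backslash\hat K$, hence in $\bar Y$ and in $\bar X$. This proves (3).

\emph{Step 6: the height.} Suppose that $\bar Z_1,\dots,\bar Z_n$ is a cluster in $\bar G$, and let $g$ be an element of infinite order stabilising each of them. By Step 5, the corresponding images of the graphs $\hat Z$ are uniformly quasiconvex. So the middle part of a long geodesic $[g^{-k},g^k]$ in $\bar Y$ is uniformly close to all $n$ of them. Its excursions into horoballs have length bounded independently of $k$. So for any $T$ it has a subsegment $\ell$ of length $2T$ with midpoint in $\bar X$.

Lift $\ell$ to $Y$ using (d). For each $i$, choose points near the two ends of $\ell$ in the relevant translate of $N_K\backslash\hat K$, and join them by a geodesic of that graph. By Step 5 this path has length bounded in terms of $T$. It therefore lifts to a path in a single $\hat Z_i$ whose ends are uniformly close to those of the lift of $\ell$. The cosets $Z_i$ are distinct, and the lift of $\ell$ lies within a uniform distance of each $\hat Z_i$, independently of $T$. This contradicts (c).
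\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fill}]
The group $G=\Map^\pm(\Sigma)$ acts coboundedly on the hyperbolic graph $\vC(\Sigma)$ \cite{MM}, so it has a Cayley graph $X$ equivariantly quasi-isometric to $\vC(\Sigma)$. The action is acylindrical \cite{Bo1}, so $(G,X,\vK)$ is a system. Apply Proposition \ref{prop_height} with a large radius until the height is zero, that is, until every member of $\vK$ has finite image. The kernel of the composite quotient meets a large ball of $X$ trivially. Since it is normal, its non-trivial elements move every curve a large distance. A periodic or reducible class moves some curve a uniformly bounded distance. So the intersection of the kernel with $\Map(\Sigma)$ is as required.
\end{proof}

\section{Rigid subgroups}\label{sec_rigid}
For the rest of the paper $G=\Map^\pm(\Sigma)$. Let $S$ be a hyperbolic surface of finite type, possibly different from $\Sigma$, and let $M\le\Map(S)$ be purely pseudo-Anosov. We write $\vE(M)$ for the set of injective homomorphisms $M\to G$ with purely pseudo-Anosov image.

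A \emph{normalisation} is a choice of a $G$-conjugate $\alpha'$ of each $\alpha\in\vE(M)$. An element $h\in M$ is \emph{bounded} if the elements $\alpha'(h)$ form a finite set. The bounded elements form a subgroup. We say that $L\le M$ is \emph{rigid in $M$} if it is non-cyclic and consists of bounded elements for some normalisation. For a finitely generated non-cyclic $L$, this says that the restrictions $\alpha|_L$ fall into finitely many conjugacy classes. Rigidity depends only on the abstract pair $L\le M$, and it persists when $M$ is enlarged.

\begin{lem}\label{lem_max}
Each rigid subgroup of $M$ lies in a unique maximal rigid subgroup. A maximal rigid subgroup $L$ contains every element of $M$ which normalises $L$ or has a non-trivial power in $L$.
\end{lem}

\begin{proof}
Only finitely many elements of $G$ conjugate one given pair of independent pseudo-Anosov classes to another. So if a non-cyclic subgroup is bounded for two normalisations, they differ by conjugators from a finite set, and they have the same bounded elements. The subgroup $L$ of bounded elements is thus the unique maximal rigid subgroup containing it. If $a$ normalises $L$, then $\alpha'(a)$ conjugates a bounded independent pair to a bounded pair, so $a$ is bounded. The last assertion holds because a pseudo-Anosov class has finitely many $k$th roots for each $k$.
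\end{proof}

\begin{lem}\label{lem_normal}
Suppose that $M$ is normal in $\Map(S)$, and that a maximal rigid subgroup $L$ is normalised by an infinite normal subgroup $B$ of $\PMap(S)$. Then $L=M$.
\end{lem}

\begin{proof}
The group $M'=M\cap\PMap(S)$ has finite centraliser, so $M\cap B\supset[M',B]$ is non-trivial. It is normal in $\PMap(S)$, so it is non-cyclic, and it lies in $L$ by Lemma \ref{lem_max}. By uniqueness $\PMap(S)$ normalises $L$. Hence $M'\le L$. By uniqueness again $M$ normalises $L$, and so $M=L$.
\end{proof}

\subsection*{The graph of rigid subgroups}
Let $\vF(M)$ be the bipartite graph whose vertices are the maximal rigid subgroups and the maximal cyclic subgroups of $M$, with edges given by inclusion. By Lemma \ref{lem_max}, two maximal rigid subgroups with non-trivial intersection have a common neighbour.

\begin{lem}\label{lem_forest}
The graph $\vF(M)$ is a forest.
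\end{lem}

\begin{proof}
Suppose that $L_0,\langle z_1\rangle,L_1,\dots,\langle z_m\rangle,L_m=L_0$ is an embedded cycle. The $z_j$ are pairwise independent. Put $H_j=\langle z_j,z_{j+1}\rangle\le L_j$, with indices modulo $m$. By Lemma \ref{lem_max} the group $H=\langle z_1,\dots,z_m\rangle$ is not rigid. So there are $\alpha_0,\alpha_1,\dots\in\vE(M)$ which are pairwise non-conjugate on $H$.

After conjugating and passing to a subsequence, $\alpha_i=c_{g_{ij}}\alpha_0$ on $H_j$, with $g_{i0}=g_{im}=1$. The element $u_{ij}=g_{i,j-1}^{-1}g_{ij}$ centralises $\alpha_0(z_j)$. Passing to a further subsequence, for $i\ge1$ we have $u_{ij}=u_{1j}\alpha_0(z_j)^{l_{ij}}$, where for each $j$ either $l_{ij}=0$ for all $i$, or $|l_{ij}|\to\infty$. Then
\[
1=u_{i1}\cdots u_{im}=\alpha_1(z_1)^{l_{i1}}\cdots\alpha_1(z_m)^{l_{im}}.
\]
The $\alpha_1(z_j)$ are pairwise independent, so every $l_{ij}$ is zero. Hence $\alpha_i=\alpha_1$ on $H$ for all $i\ge1$, a contradiction.
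\end{proof}

\subsection*{The six-punctured sphere}
Call a plane $\Pi\subset\HH^3$ \emph{closed} if the subgroup $K_\Pi\le\Gamma$ preserving each side of $\Pi$ acts cocompactly on it. The lattice $\Gamma$ is arithmetic and has closed planes \cite[Chapter 9]{MR}. Its commensurator is dense, so closed planes are dense among all planes. If two closed planes cross, then $K_\Pi\cap K_{\Pi'}$ is infinite cyclic with axis $\Pi\cap\Pi'$. By Proposition \ref{prop_cc}, the groups $K_\Pi$ may be used in test families.

\begin{lem}\label{lem_seed}
For each closed plane $\Pi$ there is a test family with the following property. If $M$ is a purely pseudo-Anosov normal subgroup of $\Map(S_{0,6})$ which virtually contains its members, then $M\cap K_\Pi$ has finite index in $K_\Pi$ and is rigid in $M$.
\end{lem}

\begin{proof}
By compactness there are closed planes $\Pi_1,\dots,\Pi_s$ crossing $\Pi$ such that every geodesic of $\Pi$ crosses a $K_\Pi$-translate of one of them. The test family consists of $K_\Pi$ and the $K_{\Pi_j}$. Put $K=M\cap K_\Pi$. After adding finitely many translates to the list of planes, which is harmless since $M$ is normal, we may assume that $K$-translates suffice. Put $K_j=M\cap K_{\Pi_j}$, let $d_j$ generate $K\cap K_j$, and let $H=\langle K,K_1,\dots,K_s\rangle$. The curves $d_j$ fill the surface $K\backslash\Pi$.

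We claim that $K$ fixes a vertex whenever $H$ acts without inversions on a tree with cyclic or trivial edge stabilisers. Suppose that some $d_j$ is hyperbolic, and let $e$ be an edge of its axis. This edge lies in the minimal subtrees of both $K$ and $K_j$. These groups are one-ended, so both meet the cyclic stabiliser of $e$ non-trivially. Hence a power of $d_j$ fixes $e$, which is absurd. So every $d_j$ is elliptic. A non-trivial cyclic splitting of a closed surface group is dual to a multicurve, and some $d_j$ would cross it. This proves the claim. It also shows that $H$ is one-ended, since in a free splitting each $K_j$ would fix the same vertex as $K$.

By Proposition \ref{prop_cc}, $H$ is a finitely generated Kleinian group without parabolics. It is therefore a torsion-free hyperbolic group, by the Scott core theorem and hyperbolisation. By Rips--Sela \cite{RS}, the inner automorphisms and the Dehn twists in cyclic splittings generate a finite-index subgroup of $\Aut H$. By the claim, every element of this subgroup acts on $K$ as a conjugation.

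Finally, Dahmani--Fujiwara \cite{DF}, building on Bowditch \cite{Bo2}, proved that $\Map(\Sigma)$ has finitely many conjugacy classes of purely pseudo-Anosov subgroups isomorphic to a given finitely presented one-ended group. So the restrictions $\alpha|_H$, for $\alpha\in\vE(M)$, are finite in number up to conjugacy and $\Aut H$. Hence the restrictions $\alpha|_K$ are finite in number up to conjugacy.
\end{proof}

We call a surface $S$ \emph{good} if there is a test family in $\Map(S)$ such that every purely pseudo-Anosov normal subgroup $M$ of $\Map(S)$ which virtually contains its members is rigid in itself.

\begin{prop}\label{prop_sphere}
The surface $S_{0,6}$ is good.
\end{prop}

\begin{proof}
We assemble the test family during the proof; none of the choices depends on $M$.

Fix a closed plane $\Pi$. For each $\gamma$ in a finite generating set of $\Gamma$, choose a geodesic transverse to both $\Pi$ and $\gamma\Pi$. Then choose closed planes $\Pi',\Pi''$ crossing along a nearby geodesic. Apply Lemma \ref{lem_seed} to all these planes, and write $L_\Pi$ for the maximal rigid subgroup containing $M\cap K_\Pi$. The planes $\Pi,\Pi',\Pi''$ cross pairwise in three distinct geodesics. So by Lemma \ref{lem_forest} we have $L_\Pi=L_{\Pi'}=L_{\Pi''}$. The same holds with $\gamma\Pi$ in place of $\Pi$. Hence $\Gamma$ normalises $L_\Pi$, and so $M\cap\Gamma$ is rigid in $M$.

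Let $\Conf$ be the space of ordered pairs $(x,y)$ of distinct points of $Q^\circ$. Let $E$ be the group of all lifts to its universal cover of the powers of $\psi^2\times\psi^2$. By the Birman exact sequence, $E$ is the preimage of $\langle\psi^2\rangle\le\PMap(Q^\circ)$ in $\PMap(S_{0,6})$. We have $E=F\rtimes\Gamma$, where $F$ is the free group of point pushes of $y$, a normal subgroup of $\PMap(S_{0,6})$.

Let $Y_\pm\subset\Conf$ be the graphs of $\psi^{\pm1}$, and call the components of their preimages in the universal cover \emph{sheets}. Exchanging $x$ and $y$ exchanges $Y_+$ and $Y_-$. So the stabiliser in $E$ of each sheet is conjugate to $\Gamma$ in $\Map(S_{0,6})$, and its intersection with $M$ determines a maximal rigid subgroup. If distinct sheets meet, then they meet over a point $(x,\psi x)$ with $\psi^2x=x$. The lift of $\psi^2\times\psi^2$ fixing the intersection point preserves both sheets. It is the pseudo-Anosov class given by $\psi^2$ with $x$ and $\psi x$ marked. These elements fall into finitely many conjugacy classes, and we add the corresponding cyclic groups to the test family. Sheets that meet now determine vertices in the same component of $\vF(M)$. So there is a component preserved both by $\Gamma$ and by the image of $\pi_1(Y_+\cup Y_-)$ in $\pi_1(\Conf)\le E$.

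We claim that this image contains $F$. In coordinates,
\[
\psi(a,b)=(a+2b,2a+3b) \quad\text{and}\quad \psi^{-1}(a,b)=(2b-3a,2a-b).
\]
The two graphs meet at the base point $x_0=(\frac12,0)$, $y_0=(\frac12,1)$. Move $x$ straight from $x_0$ to $(\frac25,\frac15)$. Along $Y_+$ the point $y$ moves straight from $y_0$ to $(\frac45,\frac75)$, and along $Y_-$ it moves straight from $y_0$ to $(\frac65,\frac35)$. These endpoints are symmetric about the corner $(1,1)$, so they agree in $Q$. Consider the loop that goes out along $Y_+$ and returns along $Y_-$. The second coordinate of $x$ stays within $\frac15$ of an even integer, and that of $y$ stays within $\frac25$ of an odd integer. We may therefore contract the path of $x$ without moving $y$. What remains is the push of $y$ once around a corner, along the arc from $y_0$ with vector $(\frac12,0)$.

The maps $z\mapsto\pm\psi^k(z-x_0)+x_0$ act on $Q^\circ$, fix $x_0$ and $y_0$, and preserve both graphs. So the image also contains the pushes around corners along the four arcs from $y_0$ with vectors $\pm(\frac12,0)$ and $\pm(\frac12,1)$. Two of these arcs lie in the seam, one in the front and one in the back. They have disjoint interiors, miss $x_0$, and end at the four corners. The four loops therefore generate $F=\pi_1(Q^\circ\sm x_0,y_0)$, as claimed.

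So $E$ preserves a component of $\vF(M)$, which is a tree with virtually cyclic edge stabilisers. If $F$ fixed no vertex, its minimal subtree would be $E$-invariant, with finitely many $F$-orbits of edges. An edge stabiliser would then map onto a finite-index subgroup of $E/F\cong\Gamma$, which is impossible. So $F$ fixes a vertex. As $F$ is not virtually cyclic, this vertex is a maximal rigid subgroup, and it equals $M$ by Lemma \ref{lem_normal}.
\end{proof}

\section{Closed surfaces}\label{sec_closed}
We now pass from $S_{0,6}$ to closed surfaces through double branched covers. Let $\rho$ be an orientation-preserving involution of a marked surface $S$, and let $C(\rho)$ be its centraliser in $\Map(S)$. We mark $S/\rho$ at the images of the marked points and of the fixed points.

\begin{lem}\label{lem_lift}
If $S/\rho$ is good, then there is a test family in $\Map(S)$ such that $M\cap C(\rho)$ is rigid in $M$ for every purely pseudo-Anosov normal subgroup $M$ of $\Map(S)$ which virtually contains its members.
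\end{lem}

\begin{proof}
There is a homomorphism $p:C(\rho)\to\Map(S/\rho)$ with kernel $\langle\rho\rangle$ and image of finite index \cite{BH,MH}. Let $f_1,\dots,f_s$ represent the right cosets of the image, and let $\vK$ be a test family showing that $S/\rho$ is good. For each $K\in\vK$ and each $i$, take a torsion-free finite-index subgroup of $p^{-1}(f_iKf_i^{-1})$. These form a test family, because the cover induces an isometric embedding of Teichm\"uller spaces.

The map $p$ carries $M\cap C(\rho)$ isomorphically to a purely pseudo-Anosov group $\bar M$. Its normal core $\bigcap f_i^{-1}\bar Mf_i$ virtually contains the members of $\vK$, so it is rigid. By Lemma \ref{lem_max}, $\bar M$ is rigid in itself.
\end{proof}

We need two facts about the subgroups that contain $C(\rho)$.

\begin{lem}\label{lem_arcs}
Suppose that $\rho$ moves exactly four of the marked points, which we call free. Let $P\le\Map(S)$ contain $C(\rho)$, and also the half twist about an arc which joins two free points and is disjoint from its image under $\rho$. Then $P$ contains the half twist about every arc joining two free points.
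\end{lem}

\begin{proof}
Any braid of the two free points of $S/\rho$ lifts to $C(\rho)$. So we may move the free points by equivariant isotopies. Let $a$ be an arc joining free points $p$ and $q$, missing the fixed points and transverse to $\rho a$. We induct on the number $d$ of interior points of $a\cap\rho a$. Note that if $a$ is obtained by joining two arcs at a third marked point and pushing off, then its half twist lies in the group generated by theirs.

Suppose that $q\ne\rho p$. If $d=0$ then $a$ projects to an embedded arc, and an element of $C(\rho)$ carries it to the given arc. If $d>0$, slide $p$ along $a$ to the first point $z$ of $a\cap\rho a$. At that moment $\rho p$ arrives at $\rho z$, a later point of $a$. This splits $a$ into two arcs with smaller values of $d$.

If $q=\rho p$, slide the other two free points until one of them lands on $a$. This splits $a$ into two arcs of the previous kind, without increasing $d$.
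\end{proof}

Call a curve \emph{split} if it is one of two components of the preimage of a non-separating simple closed curve in $S/\rho$.

\begin{lem}\label{lem_curves}
Suppose that $S$ is closed, that $\rho$ has $2k\ge4$ fixed points, and that $S/\rho$ has genus $h\ge1$. Then $\Map(S)$ is generated by $C(\rho)$ and the Dehn twist about any one split curve.
\end{lem}

\begin{proof}
The group $C(\rho)$ is transitive on split curves. Indeed, a homeomorphism of $S/\rho$ carries the image of one to the image $\bar c$ of another. It changes the class of the cover by an element of $H^1$ of the closed surface, with $\ZZ/2$ coefficients, that vanishes on $\bar c$. We correct this by pushing a branch point around a dual loop disjoint from $\bar c$. So it suffices to find generating twists about curves which are split or $\rho$-invariant.

Up to conjugacy, $\rho$ is obtained as follows. Start with the hyperelliptic involution in genus $k-1$, and a chain $m_0,\dots,m_{2k-2}$ of invariant curves. The complement of the chain is a pair of discs $D$ and $\rho D$. Add $h$ handles to each disc symmetrically, and let $c_1,\dots,c_{2h}$ be a chain in the handles added to $D$. Push $m_0$ off itself into $D$, apart from its one crossing with $m_1$. Then slide it over a handle to get a curve $d$ which meets $c_{2h}$ once and misses the other $c_i$. Construct $d'$ from $m_{2k-2}$ in the same way, using $\rho D$. The genus of $S$ is $g=2h+k-1$, and
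\[
c_1,\dots,c_{2h},\ d,\ m_1,\dots,m_{2k-3},\ d',\ \rho c_{2h},\dots,\rho c_1
\]
is a chain of $2g+1$ curves, each split or invariant. By Humphries' theorem \cite[Section 4.4]{FM}, their twists generate $\Map(S)$ together with the twist about a boundary component of a neighbourhood of the first three. If $h\ge2$ this last curve is split. If $h=1$ we may take it to be $m_0$.
\end{proof}

\begin{prop}\label{prop_good}
The surfaces $S_{g,4}$ and $S_{g,6}$ with $g\ge1$, and the closed surfaces $S_{g,0}$ with $g\ge3$, are good.
\end{prop}

\begin{proof}
We realise each surface $S$ as a regular branched cover of a sphere, whose deck group is the dihedral group of order $2q$ generated by involutions $\rho$ and $\rho'$. There are $k$ branch points with monodromy $\rho$, $k$ with monodromy $\rho'$, and $t$ with monodromy $(\rho\rho')^{\pm1}$, as in the table.
\[
\begin{array}{lcccl}
\toprule
S & q & k & t & S/\rho\cong S/\rho'\\
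\midrule
S_{g,4},\ g\text{ even} & 2 & 1 & g+1 & S_{g/2,4}\\
S_{g,4},\ g\text{ odd} & 2 & 2 & g-1 & S_{(g-1)/2,6}\\
S_{g,6},\ g\text{ even} & 3 & 1 & (g+2)/2 & S_{g/2,4}\\
S_{g,6},\ g\text{ odd} & 3 & 2 & (g-1)/2 & S_{(g-1)/2,6}\\
S_{g,0},\ g\text{ odd} & 2 & 2 & g-1 & S_{(g-1)/2,4}\\
S_{g,0},\ g\text{ even} & 2 & 3 & g-3 & S_{(g-2)/2,6}\\
\bottomrule
\end{array}
\]
If $t=0$, list the monodromies as $\rho,\rho',\rho',\rho$. Otherwise, list $k$ copies of the pair $\rho,\rho'$, and then choose the $t$ signs to make the product trivial. An arc joining the first two branch points has as its preimage a circle made of $2q$ arcs. For $S_{g,4}$ we mark the four preimages of the midpoint of the arc. For $S_{g,6}$ we mark the six preimages of its endpoints. Each of $\rho$ and $\rho'$ has $2k$ fixed points, and the genera in the table follow from the Riemann--Hurwitz formula.

By induction on $g$, starting from Proposition \ref{prop_sphere}, the quotient in the last column is good. Take the test families given by Lemma \ref{lem_lift} for $\rho$ and $\rho'$. The sphere has at least four branch points, so by lifting from it we find two independent pseudo-Anosov classes in $C(\rho)\cap C(\rho')$. Add the cyclic groups they generate. Let $M$ be a purely pseudo-Anosov normal subgroup which virtually contains all these groups. Then $M\cap C(\rho)$ and $M\cap C(\rho')$ are rigid and have non-cyclic intersection. So they lie in a single maximal rigid subgroup $L$, whose normaliser $P$ contains $C(\rho)$ and $C(\rho')$. By Lemma \ref{lem_normal}, it suffices to find an infinite normal subgroup of $\PMap(S)$ in $P$.

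For $S_{g,4}$, an arc of the circle which joins consecutive marked points through a fixed point of $\rho'$ is $\rho'$-invariant, and disjoint from its image under $\rho$. Its half twist lies in $C(\rho')$, so Lemma \ref{lem_arcs} applies. The squares of the resulting half twists generate an infinite normal subgroup of $\PMap(S)$.

For $S_{g,6}$, let $\sigma_1,\dots,\sigma_6$ be the half twists about the consecutive arcs of the circle. The group $P$ contains the deck group, and so it contains the centralisers of all three involutions. These reflect the circle in its marked points. Hence $P$ contains $\sigma_i\sigma_{i+1}\sigma_i$ and $\sigma_i\sigma_{i+3}$ for all $i$. Conjugating $\sigma_1\sigma_4$ by $\sigma_1\sigma_2\sigma_1$ and by $\sigma_3\sigma_4\sigma_3$ gives $\sigma_2\sigma_4$ and $\sigma_1\sigma_3$. So $P$ contains
\[
(\sigma_2\sigma_4)(\sigma_1\sigma_4)^{-1}(\sigma_1\sigma_3)=\sigma_2\sigma_3 .
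\]
Since it contains $\sigma_2\sigma_3\sigma_2$, it contains $\sigma_2$, and then every $\sigma_i$. Two of the six arcs miss the fixed points of $\rho$ and are exchanged by it, so Lemma \ref{lem_arcs} applies again.

For $S_{g,0}$, take an arc in the sphere joining two branch points with monodromy $\rho'$. Its preimage consists of two $\rho'$-invariant curves, exchanged by $\rho$. Their image in $S/\rho$ is non-separating, since $S/\rho$ is a double cover of the sphere with at least four branch points, two of which are the ends of the arc. So $C(\rho')$ contains the twist about a split curve, and $P=\Map(S)$ by Lemma \ref{lem_curves}.
\end{proof}

\section{Automorphisms of normal subgroups}\label{sec_aut}
Give $G$ the left-invariant word metric of a finite generating set. We use the theorem that every quasi-isometry of $G$ is at bounded distance from a left translation \cite[Theorem 1.1]{BKMM}. We also use that each non-trivial conjugacy class of $G$ is infinite. Indeed, an element with finitely many conjugates commutes with a power of every Dehn twist, so it fixes every curve, and it is trivial because the genus is at least three.

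\begin{proof}[Proof of Theorem \ref{thm_test}]
Let $\vK$ be a test family showing that $\Sigma$ is good, as given by Proposition \ref{prop_good}. Let $\alpha:N_1\to N_2$ be an isomorphism between finite-index subgroups of $N$, and put $\beta=\alpha^{-1}$. Let $M$ be the intersection of all the $G$-conjugates of $N_1\cap N_2$. These conjugates have the same index in $N$, so $M$ virtually contains every finitely generated subgroup of $N$. In particular it virtually contains the members of $\vK$, and so it is rigid in itself.

For $g\in G$, the restrictions of $\alpha c_g$ and $\beta c_g$ belong to $\vE(M)$. So there are maps $q,q':G\to G$ such that the families
\[
\alpha_g=c_{q(g)}^{-1}\,\alpha\,c_g \quad\text{and}\quad \beta_g=c_{q'(g)}^{-1}\,\beta\,c_g
\]
take finitely many values on each element of $M$. For a generator $s$ of $G$, and for $n\in N_1$, we have
\begin{align*}
\alpha_{gs}&=c_{q(gs)^{-1}q(g)}\,\alpha_g\,c_s,\\
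\alpha_{ng}&=c_{q(ng)^{-1}\alpha(n)q(g)}\,\alpha_g,\\
\beta_{q(g)}\,\alpha_g&=c_{q'(q(g))^{-1}g}.
\end{align*}
Choose independent $h_1,h_2\in M$. The elements $\alpha_g(h_i)$ form a finite subset of $N$, so after replacing each $h_i$ by a power we may assume that they all lie in $M$. Evaluate the three identities on $h_1$ and $h_2$. In each case the conjugating element takes one of finitely many independent pairs to one of finitely many others. Hence the elements
\[
q(gs)^{-1}q(g),\qquad q(ng)^{-1}\alpha(n)q(g),\qquad q'(q(g))^{-1}g
\]
range over a finite set. The same is true with $\alpha$ and $\beta$ exchanged. So $q$ and $q'$ are Lipschitz and coarsely inverse, and $q$ is a quasi-isometry.

There is therefore $f\in G$ such that $q(g)$ is at bounded distance from $fg$ for all $g$. Fix $n\in N_1$. By the finiteness of the second family of elements, $g^{-1}(n^{-1}f^{-1}\alpha(n)f)g$ takes finitely many values as $g$ ranges over $G$. So $\alpha(n)=fnf^{-1}$.

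Finally, the centraliser of $M$ is a finite normal subgroup of $G$, so it is trivial. This shows that $f$ is unique.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Apply Theorem \ref{thm_fill} to the test family of Theorem \ref{thm_test}. Every automorphism and every commensuration of the resulting group is conjugation by a unique element of $\Map^\pm(\Sigma)$.
\end{proof}

\end{document}
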